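# The scaling limit of the maximum agreement subtree of a random tanglegram

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum agreement subtree of two independent uniform binary trees with $n$ labeled leaves has size $(Z+o(1))\,n^\beta$. Here $\beta$ is a constant and $Z$ is a positive, non-constant function of two independent Brownian trees. This proves a conjecture of Aldous; even the existence of $\beta$ was open. The same limit theorem holds for uniform unlabeled tanglegrams of all four kinds counted by Billey–Konvalinka–Matsen and Gessel.

## 1. Introduction

A *labeled tanglegram* is a pair of binary trees with leaf set $[n]$. An *unlabeled tanglegram* is such a pair up to relabeling. Billey, Konvalinka and Matsen [6] counted the rooted ordered ones, and Gessel [11] counted the unordered and unrooted ones. A main motivation is that the statistics used to compare phylogenetic trees are functions of the tanglegram [16]. To use such a statistic, one needs its distribution on a random tanglegram.

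A classical example is the size of the *maximum agreement subtree*: the largest number of leaves on which the two trees induce the same tree. Write $M_n^{\rm r}$ and $M_n^{\rm u}$ for this size in a uniform labeled tanglegram, rooted and unrooted respectively.

**Previous results.** Bryant, McKenzie and Steel [7] proved that $M_n^{\rm u}=O(\sqrt n)$ with high probability. Lower bounds for the mean were proved with exponent $1/8$ by Bernstein et al. [5], $0.366$ by Aldous [3], and $0.4464$ by Khezeli [13]. Budzinski and Sénizergues [8] proved that
$$\mathbb P\big(M_n^{\rm u}<n^{1/2-\epsilon}\big)\to1\qquad\text{for }\epsilon=10^{-338}.\tag{1}$$
Aldous conjectured that there is a growth exponent, and that the normalized size has a nontrivial random limit [3, Conjecture 6]. He noted that he saw no method for proving that the exponent exists. See [4, §1.4] for a recent account.

We couple all values of $n$ by sampling the leaves from two independent Brownian trees $T,T'$.

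**Theorem A.** *There are a constant $\beta\in(0.4464,\,1/2)$ and random variables $0<Z^{\rm r}\le Z^{\rm u}<\infty$ such that*
$$n^{-\beta}M_n^{\rm r}\to Z^{\rm r},\qquad n^{-\beta}M_n^{\rm u}\to Z^{\rm u}$$
*almost surely and in every $L^p$, $p<\infty$. The limits are measurable functions of $(T,T')$ and have unbounded support. In particular, both means are asymptotic to positive multiples of $n^\beta$.*

**Theorem B.** *For a uniform unlabeled tanglegram with $n$ leaves, ordered or unordered, the size of the maximum agreement subtree divided by $n^\beta$ converges in law. The limit is $Z^{\rm r}$ in the rooted case and $Z^{\rm u}$ in the unrooted case.*

We do not find the numerical value of $\beta$. The stated bounds on it come from [13] and [8].

**Method.** We cut an optimal agreement set into pieces. Although the pieces are chosen adaptively, few of them are atypical (§4), and this gives the order $n^\beta$ (§5). We then consider the best constants comparing the normalized optima at two sample sizes. A surgery argument shows that these constants coincide (§§6–8).

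The strategy of improving optimal bi-Lipschitz constants by local modifications comes from work on the Liouville quantum gravity metric by Gwynne–Miller [12] and Ding–Gwynne [9]. A theorem of the same form, for a problem involving a single random tree, was proved by other methods in [1].

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line. Subscripts indicate dependence on parameters.

## 2. Brownian pairs and frames

A Brownian tree $T$ has a non-atomic mass measure $|\cdot|$ carried by its leaves, and its branch points have degree three. We mark two independent random leaves, the *root* and the *tip*. At each branch point, the two components not containing the root are called *clades*, and each is the *sibling* of the other. Any two clades are nested or disjoint.

**Decomposition theorem** ([2]; see [8, §2.3] for this form). *Let $|T|=1$ and sample $j\ge2$ points. With the root they span a rooted binary tree on $[j]$, their shape, which is uniform among the $(2j-3)!!$ possibilities. Cutting $T$ at the branch points of this tree gives $2j-1$ cells, one for each edge. The shape, the vector of cell masses, and the cells rescaled to mass one are independent. The masses are Dirichlet$(\frac12,\dots,\frac12)$. Each cell is a Brownian tree whose root and tip are the ends of its edge.*

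A *pair* $\omega$ consists of independent Brownian trees $T,T'$ and a Poisson process on $T\times T'\times(0,\infty)$. The intensity is the product of the two mass measures and Lebesgue measure. Let $\Pi_\lambda\subset T\times T'$ be the set of points with third coordinate at most $\lambda$.

The *area* of a product $P=R\times R'$ is $|P|=|R||R'|$. Unless stated otherwise, $|T|=|T'|=1$. A pair of area $\alpha$ at intensity $\lambda$ is equivalent to a pair of area one at intensity $\alpha\lambda$.

Let $M^{\rm u}(\lambda)$ be the largest size of a subset of $\Pi_\lambda$ that induces the same unrooted tree in $T$ and in $T'$. Define $M(\lambda)$ in the same way with the pair of roots adjoined, and $M^{\rm b}(\lambda)$ with both the roots and the tips adjoined. Adjoined points are not counted, so $M^{\rm b}\le M\le M^{\rm u}$. The terms *agreeing set* and *optimal set* refer to $M$ by default, and ties are broken by a fixed measurable rule.

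Put
$$F(\lambda)=\mathbb E[M(\lambda)\mid T,T'],\qquad f(\lambda)=\mathbb E M(\lambda).$$
Clearly $1-e^{-\lambda}\le F(\lambda)\le\lambda$. Thinning an optimal set gives $F(t\lambda)\le tF(\lambda)$ for $t\ge1$, and likewise for $M^{\rm b}$. Deleting a point lowers $M$ by at most one, and only if the point is in the optimal set. The Poisson Poincaré inequality and the Mecke formula [15] therefore give
$$\operatorname{Var}(M(\lambda)\mid T,T')\le F(\lambda).\tag{2}$$

**Frames.** Take any $j$ points of $T\times T'$ having the same rooted shape in both trees. Cut both trees into cells, and form the products of corresponding cells. These $2j-1$ products are the *pieces* of a *frame* of size $j$, and the $j-1$ pairs of cut points are its *nodes*. The generating points are forgotten.

The $j$ pieces at the leaves are *terminal*; they are products of clades. The other pieces are *internal*. The *trivial* frame has the single terminal piece $T\times T'$.

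For an internal piece $P$, let $M_P(\lambda)$ denote $M^{\rm b}(\lambda)$ computed in $P$. For terminal pieces and all other products, it denotes the rooted quantity. Optimal sets in the pieces of a frame can be glued together, so
$$M(\lambda)\ge\sum_P M_P(\lambda).\tag{3}$$
If the frame is generated by a subset of an agreeing set $A$, then $A$ is contained in the union of the pieces. If $A$ is also optimal, equality holds in (3).

Independent uniform $j$-samples from $T$ and $T'$ have the same shape with probability $1/(2j-3)!!$. They generate a given frame with probability $j!\prod_{P\text{ terminal}}|P|$. Hence, for $\Phi\ge0$,
$$\mathbb E\sum_{\text{frames of size }j}\Phi=\frac1{j!\,(2j-3)!!}\;\mathbb E_j\Big[\Phi\prod_{P\text{ terminal}}|P|^{-1}\Big].\tag{4}$$
Under $\mathbb E_j$ the shape is uniform, the two mass vectors are independent Dirichlet vectors, and the rescaled pieces are independent pairs.

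A *tripod* consists of a branch point in each tree and a matching of the three components at these points. Its three pieces are rooted at the two branch points. Sampling three points gives (4) for tripods, with prefactor $1/6$ and all three pieces regarded as terminal.

## 3. A priori estimates

Let $\gamma=(\sqrt3-1)/2=0.366\ldots$ The first lemma uses Aldous's recursion [3].

**Lemma 1.** *For $\lambda>0$ and $t\ge1$, we have $c\,t^\gamma f(\lambda)\le f(t\lambda)\le tf(\lambda)$.*

*Proof.* Let $g=\mathbb EM^{\rm b}$, and let $\xi,\xi'$ be independent Beta$(\frac12,1)$ variables. Decompose each tree using its root, its tip and one more sample. This gives
$$f(\lambda)\ge g(\lambda)\ge\mathbb Ef(\lambda\xi\xi')\ge f(\lambda)/9,\qquad g(\lambda)\ge3\,\mathbb Eg(\lambda\xi\xi').$$
Since $3\,\mathbb E(\xi\xi')^\gamma=1$, the function $\psi(x)=e^{-\gamma x}g(e^x\lambda)/g(\lambda)$ satisfies $\psi(x)\ge\mathbb E\psi(x-S)$. Here $S$ is a sum of two independent exponentials of rate $\gamma+\frac12$. Thinning gives $\psi(x)\ge e^x$ for $x\le0$.

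Start the random walk with steps $-S$ at $x\ge0$, and stop it when it becomes negative. By memorylessness the overshoot is stochastically at most $S$. Hence $\psi(x)\ge\mathbb Ee^{-S}$. ∎

A set inducing the same unrooted tree in $T$ and $T'$ is *$k$-thin* if no vertex of that tree has at least $k$ elements in each of its three branches. Let $\Theta_k(\lambda)$ be the largest size of a $k$-thin subset of $\Pi_\lambda$.

Cut each tree into cells using $n$ independent samples. Let $h,h'$ be the diameters of the two shapes, and put $H=h+h'+2$. The height of a uniform binary tree has $p$-th moment $O(n^{p/2})$ [10], so $\|H\|_p\le C_p\sqrt n$.

**Lemma 2.** *For all $k>0$, we have $\Theta_k\le H\big(k+\max_{R,R'}M^{\rm u}_{R\times R'}\big)$, where $R$ and $R'$ range over the cells of $T$ and $T'$.*

*Proof.* In the tree of a $k$-thin set, start at a centroid and follow its two largest branches to two leaves, always entering the larger sub-branch. Every subtree hanging off this path is a smallest branch at its vertex, so it has fewer than $k$ elements.

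The corresponding geodesic in $T$ passes through at most $h$ cells. At most $h+1$ components of its complement contain a sample or the root. Every other component lies in the cell where it is attached. The same holds in $T'$.

Thus all but at most $H$ of the hanging subtrees lie in products of cells along the two geodesics. These products, together with those containing the two ends of the path, form a sequence that is monotone in both coordinates. So there are at most $h+h'$ of them. ∎

**Lemma 3.** *For $p,r\ge1$ and $a,\epsilon>0$:*

* (a) $\|M^{\rm u}(r)\|_p\le C_pf(r)$;
* (b) $\mathbb P(M(ar)\ge f(r))\le Ca$;
* (c) $\|\Theta_{f(r)}(ar)\|_p\le C_p(1+a)^{0.26}f(r)$;
* (d) $\mathbb P(M^{\rm b}(r)\le\epsilon f(r))\le C(\epsilon+1/r)^{1/10}$.

*Proof.* We may assume $p\ge100$. Fix $r_1\ge1$ and let $\kappa=\sup_{1\le r\le r_1}\|M^{\rm u}(r)\|_p/f(r)$, so that $1\le\kappa<\infty$. Let $1\le r\le r_1$ and $\alpha\le1$. Use Lemma 1 when $\alpha r\ge1$, and Poisson moments when $\alpha r<1$. This gives
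$$\mathbb EM^{\rm u}(\alpha r)^p\le C_p\big(\kappa^pf(r)^p\alpha^{\gamma p}+\min(\alpha r,1)\big)\le C_p\kappa^pf(r)^p\,\alpha.\tag{5}$$

Let $K$ be the largest integer such that some tripod has $M_P(r)\ge K$ in all three pieces. By (4) and (5),
$$\mathbb P(K\ge y)\le C_p(\kappa f(r)/y)^{3p},$$
so $\|K\|_{2p}\le C_p\kappa f(r)$. Some piece of every tripod avoids both roots, so $K\le M(r)$ and $\|K\|_1\le f(r)$. Interpolation gives $\|K\|_{3p/2}\le C_p\kappa^\theta f(r)$ for some $\theta=\theta(p)<1$.

Every set counted by $M^{\rm u}(r)$ is $(K+1)$-thin. Apply Lemma 2, bounding the $p$-th power of the maximum by a sum. The cell masses have moments of order $\gamma p$ at most $C_pn^{-\gamma p}$, and the products of cells are independent of $H$. Therefore
$$\kappa\le C_p\sqrt n\,\big(\kappa^\theta+n^{2/p}(\kappa n^{-2\gamma}+1)\big).$$
Since $\frac12+\frac2p<2\gamma$, taking $n$ large bounds $\kappa$ independently of $r_1$. This proves (a), and (b) follows from (5).

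For (c), apply Lemma 2 with $n=\lceil\sqrt a\,\rceil+1$, using $\|M^{\rm u}(sr)\|_p\le C_p(1+s)f(r)$ for $s>0$. The resulting bound is $C_pn^{1/2+2/p}f(r)$.

For (d), decompose each tree using its tip and $j$ further samples, where $2\le j\le r^{1/10}$. Pair the cells containing corresponding samples. An agreeing set in any one of these $j$ products is counted by $M^{\rm b}$. With probability at least $1-C/j$, all $2j$ of these cells have mass at least $j^{-5}$. Given such masses, (a) and the Paley–Zygmund inequality show that the products independently satisfy $M_P(r)\ge j^{-10}f(r)/2$ with probability at least $c$. Now take $j=\lfloor(4\epsilon+1/r)^{-1/10}\rfloor$. If this is less than $2$, there is nothing to prove. ∎

By (c) and Lemma 1, thin sets are small:
$$\mathbb E\,\Theta_{f(\lambda/a)}(\lambda)\le Ca^{-0.1}f(\lambda)\qquad(1\le a\le\lambda).\tag{6}$$

## 4. Coarse-graining an optimal set

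Fix $r\ge1$ and $\rho\ge2$. In this section,
$$\lambda=r\rho,\qquad k=f(r),\qquad M_P=M_P(\lambda),\qquad a_P=\rho|P|.$$
A terminal piece is *heavy* if $M_P\ge k$. By Lemma 3(b), this has probability at most $Ca_P$ under $\mathbb E_j$, given the masses. A nontrivial frame or a tripod is *heavy* if all its terminal pieces are.

Call a vertex in the rooted tree of an agreeing set *fat* if both its child subtrees have at least $k$ elements. The last common ancestor of two fat vertices is fat. So the fat vertices are the nodes of a frame generated by a subset of the agreeing set. We call it the *$k$-frame*. It is trivial or heavy, and the part of the set in each piece is $k$-thin.

A *local property* of a piece is one that depends only on its type (terminal or internal), on $a_P$, and on the rescaled pair inside it. Let $p(a)$ be its probability when $a_P=a$, maximized over the two types. Its *frequency* is $\int p\,d\nu$, where $\nu$ is the probability measure on $(0,\infty)$ given by
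$$\nu(da)\propto a^{-7/8}(1+a)^{-1}\,da.$$

A terminal piece is heavy and has the property with probability at most $(Ca)^{3/4}p(a)^{1/4}$. Also, $\mathbb E_j\prod|P|^{-1/4}$ is finite. So (4) gives
$$\mathbb E\,\#\{\text{heavy frames of size}\le3\text{ having a piece with the property}\}\le C\rho^3\sup_ap(a)^{1/4}.\tag{7}$$
The same bound holds for tripods.

Define the following function of the two trees:
$$W=W_\rho=\max_{i\in\mathbb Z_{\ge0}}2^{i/3}F(2^{-i}\rho).$$
Always $W\ge c\rho^{1/3}$. Since $\gamma>1/3$, Lemma 1 gives $\mathbb EW\le Cf(\rho)$.

For a node $v$ of a frame, its *star* in either tree is the union of the three cells adjacent to $v$. Let $A_v$ be $\rho$ times the product of the masses of its two stars.

**Lemma 4.** *In every frame, at most $CF(\rho/t)$ pieces have $a_P\ge t$, and at most $CF(\rho/t)$ nodes have $A_v\ge t$. For $t\ge1$ these bounds are at most $Ct^{-1/3}W$.*

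*Proof.* Given the trees, a product of area at least $t/\rho$ meets $\Pi_{\rho/t}$ with probability at least $1-1/e$. Choosing one point from each of several pieces gives an agreeing set. This proves the first bound.

Among the nodes with $A_v\ge t$, keep the larger class of depth parity, so that the stars do not overlap. Then discard the nodes that have kept descendants in both child branches. At least a quarter of the original nodes remain.

Choose at most one point in each remaining product of stars. In either tree, the subtree spanned by the root and the other chosen points has no branch point inside a given star. So moving a point within its star does not change the shape. Moving every point into the lower cell of its star shows that the chosen points agree. ∎

The next lemma controls the adaptive choice of a frame.

**Lemma 5.** *Let a local property have frequency at most $q\in(0,1]$. With probability at least $1-C/\rho$, every heavy frame has at most $Cq^cW+C\log\rho$ pieces with the property.*

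*Proof.* The root piece of a heavy frame is also the root piece of a heavy frame of size two. By (4), the probability that some such piece has a side of mass less than $\rho^{-6}$ is at most $C\rho^2\rho^{-3}$. So we consider only frames whose two root cells have mass at least $\rho^{-6}$.

Let $N$ be the number of non-root pieces with the property. We claim that
$$\mathbb E\sum_{\text{such heavy frames of size }j}q^{-N/4}\prod_v(1+A_v)^{-4}\le C^j\rho^{11}.\tag{8}$$

Apply (4), and write the masses of each non-root piece as $x/\sqrt\rho$ and $y/\sqrt\rho$. The prefactor and the Dirichlet constants contribute at most $C^j$, because $\Gamma(j-\frac12)^2\le C\,j!\,(2j-3)!!$. The root cells contribute at most $\rho^6$. The factors $|P|^{-1}$ and the change of variables contribute $\rho^j\rho^{-(j-1)}=\rho$.

Put $g(a)=1+(p(a)/q)^{1/4}$, so that $\int g\,d\nu\le2$. What remains of the integrand is at most a product of the following factors:

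* $C(xy)^{-3/4}g(xy)$ for each terminal piece;
* $(xy)^{-1/2}g(xy)$ for each non-root internal piece;
* $(1+A_v)^{-4}$ for each node.

For all $x,y>0$,
$$\iint\frac{(x_1y_1)^{-3/4}g(x_1y_1)}{\big(1+(x+x_1)(y+y_1)\big)^2}\,dx_1dy_1\le C(xy)^{-1/8}.\tag{9}$$
To see this, rescale so that $x=y=\sqrt a$. Substitute $x_1=\sqrt z\,e^\tau$ and $y_1=\sqrt z\,e^{-\tau}$, which has Jacobian one. The denominator is at least $(1+z)(az)^{1/8}e^{|\tau|/4}$. So the integral is at most $Ca^{-1/8}\int g\,d\nu$.

Now integrate from the leaves toward the root. At each node, $(1+A_v)^4$ is at least the product of the denominators in (9) for its two children. Integrating out the children therefore gives a factor $C(xy)^{-1/4}$, which turns the parent's factor into that of a terminal piece. At the lowest node we instead use (9) with $x=y=1$. This costs a factor $C\rho^4$, since all variables are at most $\sqrt\rho$. This proves (8).

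By Markov's inequality, with probability at least $1-1/\rho$, all the frames considered satisfy
$$N\log(1/q)\le Cj+C\log\rho+16\sum_v\log(1+A_v).$$
By Lemma 4, at most $\min(j,Ct^{-1/3}W)$ nodes have $A_v\ge t$, for $t\ge1$. So the last sum is at most $Cj\log(2+W/j)$.

Any piece of a frame remains a piece in the subframe generated by at most three suitable terminal pieces. Subframes of heavy frames are heavy. So we may pass to a subframe of size at most $3N$ that retains all $N$ pieces. It follows that
$$N\log(1/q)\le CN\log(2+W/N)+C\log\rho.$$
If $q$ is below an absolute constant, this forces $N\le\log\rho$ or $N\le Cq^cW$.

Finally, apply this case to the property $a_P<t_0$, for a small constant $t_0$. By Lemma 4, at most $CF(\rho/t_0)\le CW$ other pieces exist. So every heavy frame has at most $CW+C\log\rho$ pieces, which covers the remaining values of $q$. ∎

**Proposition 6.** *Let a local property have frequency at most $q\in(0,1]$. With probability at least $1-C\rho^{-1/2}$, the $k$-frame of the optimal set satisfies*
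$$\sum_{P\text{ with the property}}(1+M_P/k)\le C(q+1/\rho)^c\,W.$$

*Proof.* Define $\zeta_P$ so that $k\,\zeta_P(1+a_P)^{0.26}$ equals $\Theta_k(\lambda)$ computed in $P$. For the pieces of our frame, this quantity bounds $M_P$. Young's inequality gives
$$(1+M_P/k)^{1.1}\le(1+\zeta_P)^{24}+(1+a_P)^{0.3}.$$
By Lemmas 4 and 5, the second terms sum to at most $CW$.

By Lemma 3(c), the property $\zeta_P\ge y$ has probability at most $C_py^{-p}$, for every $p$ and every area. Every piece of a heavy frame belongs to a heavy frame of size at most three. So by (7), with probability at least $1-C/\rho$, all pieces of our frame have $\zeta_P\le\rho^{0.01}$.

Apply Lemma 5 to the $O(\log\rho)$ properties $\zeta_P\ge2^i$, with $p$ large. The first terms then sum to at most $CW+C\rho^{0.24}\log\rho\le CW$.

Thus $\sum_P(1+M_P/k)^{1.1}\le CW$. Hölder's inequality, Lemma 5 and the bound $W\ge c\rho^{1/3}$ finish the proof. ∎

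## 5. The order of magnitude

**Proposition 7.** *There is $\beta\in[\gamma,1/2)$ such that $c\lambda^\beta\le f(\lambda)\le C\lambda^\beta$ for $\lambda\ge1$. Moreover, for $r\ge1$ and $\rho\ge2$, with probability at least $1-C\rho^{-c}$,*
$$c\,f(r)W_\rho\le M(r\rho)\le Cf(r)W_\rho.\tag{10}$$

*Proof.* The upper bound in (10) is Proposition 6 with $q=1$.

Next we show that for each $\epsilon>0$, with probability at least $1-C_\epsilon\rho^{-1/2}$,
$$M(r\rho)\ge c_\epsilon f(r)\big(M(\rho)-\epsilon W_\rho\big).\tag{11}$$
Apply Proposition 6 with $1$ in place of $r$. Then $k\le1$, so the $k$-frame has at least $M(\rho)$ pieces. By Lemma 3(d), the property $M_P(r\rho)\le c_\epsilon f(r)$ has arbitrarily small frequency if $c_\epsilon$ is small and $r$ is large. So at most $\epsilon W_\rho$ pieces have it, and (3) gives (11). For bounded $r$, simply use $M(r\rho)\ge M(\rho)$.

Combine these two bounds with Lemma 3(d) and $\mathbb EW_\rho\le Cf(\rho)$. For large $\rho$ we obtain
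$$cf(r)f(\rho)\le f(r\rho)\le Cf(r)f(\rho).$$
For bounded $\rho\ge1$ this follows from Lemma 1. Fekete's lemma, applied in both directions, gives $f(\lambda)\asymp\lambda^\beta$. Lemma 1 gives $\beta\ge\gamma$, while (1) and Lemma 3(d) give $\beta<1/2$.

It remains to prove the lower bound in (10). By Lemma 3(d) and the conditional Markov inequality, $F(\rho)\ge\rho^{0.35}$ with probability at least $1-C\rho^{-c}$. On this event, let $\rho_0=2^{-i}\rho$ attain the maximum defining $W_\rho$. Then
$$W_{\rho_0}=F(\rho_0)\ge\rho_0^{1/3}\rho^{1/60}.$$
Since $F(\rho_0)\le\rho_0$, we also have $\rho_0\ge\rho^{1/40}$.

Take a union bound over the $O(\log\rho)$ possible values of $\rho_0$. By (2) we may assume $M(\rho_0)\ge F(\rho_0)/2$. We may also assume (11) for $(2^ir,\rho_0)$ with $\epsilon=1/4$. Then
$$M(r\rho)\ge cf(2^ir)F(\rho_0)\ge cf(r)W_\rho.\qquad∎$$

A clade is *$\delta$-balanced* if its sibling has at least $\delta$ times its mass. In the notation of §4, a *site* is a terminal piece $P=Q\times Q'$ of the $k$-frame of the optimal set such that $Q$ and $Q'$ are $\delta$-balanced, $\delta\le a_P\le1/\delta$, and $M_P\le k/\delta$.

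**Lemma 8.** *For a suitable absolute constant $\delta>0$, there are at least $\delta M(r\rho)/k$ sites with probability at least $1-C\rho^{-c}$.*

*Proof.* Write $M=M(r\rho)$, and assume $\rho$ is large. By (10) we may assume $W\le CM/k$. The property $M_P>yk$ has probability at most $(1+a_P)/y$, so its frequency tends to zero as $y\to\infty$.

By Proposition 6, for a large constant $y$ the pieces with $M_P\le yk$ carry at least half of $M$. So there are at least $cM/k$ pieces, and more than half of all pieces are terminal.

Discard a terminal piece if $M_P>k/\delta_1$, if it or its sibling piece has $a<\delta_1$, or if its parent node has $A_v>1/\delta_1$. For small $\delta_1$, Proposition 6 and Lemma 4 show that at most half are discarded.

Consider a remaining piece with masses $m,m'$, whose sibling piece has masses $m_1,m_1'$. Then $\rho m_1m_1'\ge\delta_1$ and $\rho mm_1'\le1/\delta_1$. Hence $m_1\ge\delta_1^2m$, and similarly $m_1'\ge\delta_1^2m'$. ∎

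## 6. Comparing two intensities

Let $\lambda_n,\mu_n\to\infty$, and put
$$X=\lambda_n^{-\beta}M(\lambda_n),\qquad Y=\mu_n^{-\beta}M(\mu_n).$$
We use this notation for pairs of any area, and write $X(P)$ and $Y(P)$ for the values in a product $P$. At a fixed area, $X$ and $Y$ are tight in $(0,\infty)$.

Say that $(\lambda_n,\mu_n)$ is *within* a closed interval $I$ if, for every fixed area, $\operatorname{dist}(Y/X,I)\to0$ in probability. By (10), there is an absolute constant $\Lambda$ such that every pair of sequences is within $[1/\Lambda,\Lambda]$.

In this section and the next, assume that $(\lambda_n,\mu_n)$ is within $[b,b_+]\subset[1/\Lambda,\Lambda]$. Exchanging the two sequences replaces this interval by $[1/b_+,1/b]$.

**Lemma 9.** *Fix an area and $\epsilon>0$. With probability tending to one:*

* (a) *$Y\ge(b-\epsilon)X$ also holds with $M^{\rm b}$ in place of $M$;*
* (b) *$Y(T\times Q')\ge bX(T\times Q')-\epsilon$ for all clades $Q'$ of $T'$, and for $Q'=T'$.*

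*Proof.* By rescaling, assume the area is one. Take $k=f(\lambda_n/a)$ with $a$ large and fixed. Call a product $P$ of clades *faulty* if $M_P(\lambda_n)\ge k$ and $Y(P)<(b-1/a)X(P)$. At a given area, the probability of this is at most $Ca|P|$ and tends to zero.

By (4) and dominated convergence, with probability tending to one no heavy frame of size two has a faulty terminal piece. The same holds for products of clades hanging off the two root-to-tip paths. Indeed, one extra sample selects such a product with probability $|P|$, and the decomposition theorem applies.

An optimal set for $M^{\rm b}$ splits into groups lying in such hanging products. The groups with fewer than $k$ elements together form a $k$-thin set. Similarly, an agreeing set in $T\times Q'$ consists of a $k$-thin set and the two child subtrees of its lowest fat vertex, if it has one.

In both cases, discard the thin set and replace each remaining group by the $Y$-optimal set of its product. By (6), the loss tends to zero in probability as $a\to\infty$. ∎

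**Lemma 10.** *Let $\epsilon>0$. For all sufficiently large $n$ and all $\rho\ge2$, a pair of area $\rho$ satisfies*
$$\mathbb P\big(Y\ge(b-\epsilon)X\big)\ge1-C_\epsilon\rho^{-c},$$
*where $C_\epsilon$ depends only on $\epsilon$. There is also an absolute constant $q_0>0$ with the following property. If $\eta\in(0,1]$ and*
$$\int\mathbb P_{\text{area }a}\big(Y<(b+\eta)X\big)\,\nu(da)\le q_0\quad\text{for all large }n,\tag{12}$$
*then $b$ may be replaced by $b+\delta\eta/2$ in the conclusion.*

*Proof.* Take $r=\lambda_n$, and use the $k$-frame of the $X$-optimal set. By (3), $X=\sum X(P)$ and $Y\ge\sum Y(P)$.

By the hypothesis and Lemma 9(a), the property $Y(P)<(b-\epsilon/2)X(P)$ has frequency tending to zero. By Proposition 6 and (10), the pieces with this property carry an arbitrarily small fraction of $X$ once $n$ and $\rho$ are large. This proves the first statement.

If $q_0$ is small, then (12), Proposition 6 and Lemma 8 give at least $\delta M(\lambda_n)/(2k)$ sites with $Y(P)\ge(b+\eta)X(P)$. Each contains at least $k$ points of the optimal set. Together they contribute an additional $\delta\eta X/2$. ∎

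## 7. Surgery

**Proposition 11.** *For each $\Delta>0$ there is $\eta>0$ with the following property. If $b_+-b\ge\Delta$, then (12) holds along a subsequence, possibly after exchanging the two sequences.*

Put $D=Y-bX$. We will plant regions on which $D$ is positive and force the $X$-optimal set to use them. Counting the plantings in two ways will show that $D$ is rarely close to zero.

The proof uses parameters $d,\tau,V,N,\eta,L$. They are chosen in this order and depend only on $\Delta$. The notation $o(1)$ refers to $n\to\infty$ with all of them fixed.

### Step 1. Random masses and scales

Let $\mathbf P$ be the $\sigma$-finite law of a pair whose masses have density $(mm')^{-3/2}$, and let $\mathbf E$ denote integration against it.

Sum over the clades $Q$ of $T$. By the decomposition theorem with $j=2$, the masses of $Q$, of its sibling and of the rest of $T$ have joint density proportional to $m_1^{-3/2}m_2^{-3/2}m_0^{-1/2}$. Given these masses, the three parts are independent Brownian trees. This gives the following resampling property, which also holds in $T'$.

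**(R)** Under the measure $\mathbf E\sum_Q$, the clade $Q$ and its complement (with the attachment point marked) have a product law. The clade is a Brownian tree whose mass has density $m^{-3/2}$.

For a large absolute constant $K$, let
$$\Omega=\{|T|,|T'|\in[1/K,K],\ X\ge1/K,\ D\le\eta\}.$$
Choose $K$ so that, for large $n$, the cases in which the area or $X$ lies outside $[1/K,K]$ contribute at most $q_0/2$ to (12). Under $\mathbf P$ restricted to masses in $[1/K,K]$, the area has density bounded below on $[1/K,K]$. So it suffices to make $\mathbf P(\Omega)$ smaller than a certain absolute constant. Then (12) holds with $\eta/K$ in place of $\eta$.

Consider the $L$ scales $s=2^{-i}$, $L\le i<2L$, and write $u=s^\beta$. Apply Lemma 8 with $r=s\lambda_n$ and $\rho=|T||T'|/s$. Outside a set of measure $C2^{-cL}$, every $\omega\in\Omega$ has at least $c/u$ sites at scale $s$. Each site $Q\times Q'$ satisfies $X(Q\times Q')\le C_0u$ for an absolute constant $C_0\ge1$, and
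$$Q,Q'\text{ are }\delta\text{-balanced},\qquad\delta s\le|Q||Q'|\le s/\delta.\tag{13}$$

Put $t=(2\Lambda)^{1/\beta}$. Call a clade *admissible* if it is $(\delta/t)$-balanced and has mass at least $\delta4^{-L}/K$. Masses grow geometrically along a chain of balanced clades. Hence:

**(O)** In a tree of mass at most $tK$, each point lies in at most $CL$ admissible clades. In particular, the number of admissible clades is bounded in terms of $L$.

Let $U,U'$ be independent and uniform on $[0.1,0.2]$, and let $\bar b=(b+b_+)/2$. In a pair of area $\delta sUU'$, one of the events $Y\ge\bar bX$ and $X\ge Y/\bar b$ has probability at least $1/2$. Both $\bar b-b$ and $1/\bar b-1/b_+$ are at least $\Delta/(2\Lambda^2)$.

Pass to a subsequence, and exchange the sequences if necessary. By Lemma 3(d), there are then $d=d(\Delta)>0$ and a set $\mathcal S$ of at least $L/2$ scales such that
$$\mathbb P_{\text{area }\delta sUU'}(D\ge3du)\ge0.4\qquad(s\in\mathcal S).\tag{14}$$

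### Step 2. The gadget

Fix $s\in\mathcal S$ and masses $|Q|,|Q'|$ satisfying (13). Put $\theta=\big(\delta s/(|Q||Q'|)\big)^{1/2}\in[\delta,1]$.

Build a tree $G$ of mass $|Q|$ by gluing five cells along the rooted shape $((S_1,R),S_2)$. The cells are the terminal cells $S_1,R,S_2$, the cell $E$ just below $S_1$ and $R$, and the root cell. Thus $G_1=E\cup S_1\cup R$ and $S_2$ are sibling clades.

Give $R$ and $S_2$ relative mass $\theta U$, and give $S_1$ and $E$ relative mass $\tau\theta U$, using an independent copy of $U$ each time. Here $0<\tau<1$. The root cell takes the remaining mass. Build $G'$, of mass $|Q'|$, in the same way.

The ten cells are independent Brownian trees, with one exception. For $i=1,2$, we condition $(S_i,S_i')$ on the event that $N$ samples from each have the same shape. Given either one of these two trees, this event has probability $1/(2N-3)!!$. So the conditioning does not change their marginal laws.

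Compare the gadget with independent Brownian trees of the same masses. By the decomposition theorem:

* the laws of $G$ and of $G'$ each have density at most $\kappa_1=\kappa_1(\tau)$;
* their joint law has density at most $\kappa_2=\kappa_2(\tau,N)$.

It is essential that $\kappa_1$ does not depend on $N$.

We claim that if $\tau$ is small, $V\ge C_0$ is large, and then $N$ is large, the following hold together with probability at least $0.3$ for large $n$.

* **(G1)** $D(G_1\times G_1')\ge du$.
* **(G2)** The sum of $X$ over the 23 products of cells other than $S_1\times S_1'$ and $S_2\times S_2'$ is at most $Vu$.
* **(G3)** $X(S_i\times S_i')\ge4Vu$ for $i=1,2$.

For (G1), gluing gives $Y(G_1\times G_1')\ge Y(S_1\times S_1')+Y(R\times R')$. Also, $X(G_1\times G_1')$ is at most the sum of $X$ over its nine products of cells. The seven products other than these two have area at most $\tau s$, so their total has mean at most $C\tau^\beta u+o(1)$. By the density bound, $D(S_1\times S_1')\ge-du$ with probability $1-o(1)$. Finally, (14) applies to $R\times R'$.

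Property (G2) follows from Markov's inequality, since each of the 23 products is a pair of independent trees with area at most $s/\delta$.

For (G3), the $N$ samples generate a frame of $S_i\times S_i'$ whose law is the one used in $\mathbb E_N$. With probability tending to one as $N\to\infty$, at least $cN$ of its terminal pieces have both relative masses at least $1/N$. By Lemma 3(d), independence and (3), we get $X(S_i\times S_i')\ge c\tau^{2\beta}N^{1-2\beta}u$ with high probability. This suffices because $\beta<1/2$.

### Step 3. The optimal set uses the gadget

Let $Q\times Q'$ be a site of $\omega\in\Omega$. Form $\omega'$ by replacing $Q,Q'$ with $G,G'$. Keep the Poisson points in $(T\setminus Q)\times(T'\setminus Q')$, and sample all the others afresh. If (G3) holds, then (3) gives
$$X(\omega')\ge X(\omega)-C_0u+X(S_1\times S_1')+X(S_2\times S_2')\ge X(\omega).\tag{15}$$
The surgery *succeeds* if (G1)–(G3) hold and the $X$-optimal set $A$ of $\omega'$ meets both $S_1\times S_1'$ and $S_2\times S_2'$.

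Suppose that (G1)–(G3) hold but the surgery fails. Let $O$, $B$ and $B'$ be the parts of $A$ in
$$(T\setminus Q)\times(T'\setminus Q'),\qquad G\times(T'\setminus Q'),\qquad(T\setminus Q)\times G'$$
respectively. Write $w$ for cardinality divided by $\lambda_n^\beta$. Since $A$ misses one of the products $S_i\times S_i'$, properties (G2), (G3) and inequality (15) give
$$w(O)+w(B)+w(B')\ge X(\omega)+2Vu.$$
Suppose $w(B)\ge w(B')$; the other case is symmetric. Then $w(O)+2w(B)\ge X(\omega)+2Vu$. In particular $B$ is nonempty.

We now detect this failure by a surgery on one tree only. Form $\omega''$ from $\omega$ by replacing $Q$ with $G$ and multiplying the mass of $G$ by $t$. Leave $T'$ and the points of $(T\setminus Q)\times T'$ unchanged. On $G\times(T'\setminus Q')$, use the points of $\omega'$ with their third coordinates divided by $t$. On $G\times Q'$, use fresh points.

In $\omega''$ the set $O\cup B$ agrees, and $B\subset\Pi_{\lambda_n/t}$. So there is a set $Q''$, either a clade of $T'$ or $T'$ itself, that contains the second coordinates of $B$ and none of those of $O$.

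Call a clade $J$ of the first tree *regular* if, for every clade $Q''$ of $T'$ and for $Q''=T'$,
$$M_{J\times Q''}(\lambda_n)\ge2M_{J\times Q''}(\lambda_n/t)-u\lambda_n^\beta.$$
Call $J$ *$s$-loaded* if the $X$-optimal set has $w$-weight at least $Vu$ in $J\times T'$.

If $G$ is regular in $\omega''$, then replacing $B$ by the optimal set of $G\times Q''$ gives $X(\omega'')\ge X(\omega)+Vu$. An agreeing set of $\omega''$ has weight at most $X(\omega)$ outside $G\times T'$. So in $\omega''$ the clade $G$ is admissible, and it is either irregular or $s$-loaded.

Now apply (R). Replacing the clade costs a density factor $\kappa_1$, and rescaling its mass costs a factor $t^{1/2}$. Summed over sites and integrated over $\Omega$, the probability of these failures is therefore at most
$$\kappa_1t^{1/2}\,\mathbf E\big[\mathbf 1_{\{|T|,|T'|\in[1/K,tK]\}}\,\#\{\text{admissible clades that are irregular or }s\text{-loaded}\}\big].$$

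The sequences $(\lambda_n/t,\lambda_n)$ are within $[1/\Lambda,\Lambda]$, and $t^\beta/\Lambda=2$. So by Lemma 9(b), (R) and (O), the irregular clades contribute $o(1)$.

For a fixed clade, the values of $u$ at which it is loaded sum to at most $C/V$ times its weight. So (O) gives
$$\sum_su\cdot\#\{\text{admissible }s\text{-loaded clades}\}\le CLX/V.$$
Since $|\mathcal S|\ge L/2$, there is a scale $s\in\mathcal S$, depending on $n$, at which the failures in both trees contribute at most $C\kappa_1/(Vu)+o(1)$. Fix this scale. Then
$$\Sigma:=\mathbf E\Big[\mathbf 1_\Omega\sum_{\text{sites}}\mathbb P(\text{success})\Big]\ge\frac cu\big(\mathbf P(\Omega)-C2^{-cL}\big)-\frac{C\kappa_1}{Vu}-o(1).\tag{16}$$

### Step 4. Counting backward

Each vertex of the $X$-optimal set determines two *child products*: the matched pairs of clades at its two branch points. For a clade $Q$ of either tree, let $\tilde w(Q)$ be $\mu_n^{-\beta}$ times the number of points of the $Y$-optimal set with a coordinate in $Q$.

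In any configuration, let $\mathcal C$ be the set of products of clades $Q\times Q'$ that satisfy (13) and the following two conditions.

1. Some vertex of the $X$-optimal set has child products $P_1,P_2\subset Q\times Q'$ with $D(P_1)\ge du$, and its four child clades have relative mass at least $\delta/10$ in $Q$ or $Q'$. Call such a vertex *marked*.
2. The whole configuration satisfies $D\le\eta+\tilde w(Q)+\tilde w(Q')$.

After a successful surgery, $G\times G'\in\mathcal C(\omega')$. Condition 1 holds with $P_1=G_1\times G_1'$ and $P_2=S_2\times S_2'$. Condition 2 follows from (15), from $D(\omega)\le\eta$, and from $Y(\omega')\le Y(\omega)+\tilde w(G)+\tilde w(G')$. Applying (R) in both trees gives
$$\Sigma\le\kappa_2\,\mathbf E\big[\mathbf 1_{\{|T|,|T'|\in[1/K,K]\}}\,|\mathcal C|\big].\tag{17}$$

We now bound $|\mathcal C|$. By balance, a given marked vertex arises from at most $C$ members of $\mathcal C$. The total area of its two child products is at most $s/\delta$, and this total increases by at least $\delta^3s/100$ on passing to a marked ancestor. So chains of marked vertices have bounded length. Hence there are $m\ge c|\mathcal C|$ pairwise incomparable marked vertices.

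If $m\ge1$, their child products are the terminal pieces of a frame generated by a subset of the $X$-optimal set. All these terminal pieces have area at least $\delta^3s/100$. Frames with this last property have bounded size, and by (4) their expected number is finite.

By the hypothesis, Lemma 9(a) and dominated convergence, the following holds outside a set of measure $o(1)$: in every such frame, the negative parts of the $D(P)$ sum to at most $\eta$. Then (3) gives
$$D\ge\sum_PD(P)\ge m\,d\,u-\eta.$$

If $D\le3\eta$, it follows that $m\le4\eta/(du)$. If $D>3\eta$, condition 2 shows that each member of $\mathcal C$ has a side with $\tilde w\ge\eta$. By (O), there are at most $CLY/\eta$ such admissible clades. Each of them accounts for at most $10/\delta$ of our $m$ vertices.

In both cases,
$$|\mathcal C|\le C\Big(\frac{\eta}{du}+\frac{LY}{\eta}\Big).$$
The exceptional set contributes $o(1)$ to (17), because $|\mathcal C|$ is bounded in terms of $L$.

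Combine this with (16) and (17), and use $u\le2^{-\beta L}$. We get
$$\mathbf P(\Omega)\le C\Big(\frac{\kappa_1(\tau)}V+\frac{\kappa_2(\tau,N)\,\eta}d+\frac{\kappa_2(\tau,N)\,L2^{-\beta L}}\eta+2^{-cL}\Big)+o(1).$$
Given $d$ and $\tau$, choose $V$ large, then $N$ as in Step 2, then $\eta$ small, and finally $L$ large. This makes the right side as small as required, and proves Proposition 11. ∎

## 8. Proof of Theorem A

**The interval collapses.** Let $\Delta_*$ be the infimum of all $\Delta$ such that every pair of sequences has a subsequence within an interval of length at most $\Delta$. Suppose that $\Delta_*>0$.

Given $(\lambda_n,\mu_n)$, put $\rho_n=\min(\lambda_n,\mu_n)^{1/2}$. For any $\epsilon>0$, a subsequence of $(\lambda_n/\rho_n,\mu_n/\rho_n)$ is within an interval $I$ of length at most $\Delta_*+\epsilon$. Apply Lemma 10 to these sequences in both orders, at areas $\alpha\rho_n$ with $\alpha$ fixed. It shows that $(\lambda_n,\mu_n)$ is also within $I$ along this subsequence.

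If $I$ has length at least $\Delta_*/2$, then Proposition 11 and Lemma 10 shorten it along a further subsequence. The gain is a positive amount depending only on $\Delta_*$. For small $\epsilon$, this contradicts the definition of $\Delta_*$.

Thus $\Delta_*=0$. By a diagonal argument, every pair of sequences has a subsequence within a single point $\{b\}$.

**The point is $1$.** Otherwise we may assume $b>1$. Put $g(\lambda)=\lambda^{-\beta}f(\lambda)$ and fix a large $n$. By Lemmas 10 and 3(a), there is $b'>1$ such that $g(\mu_n\rho)\ge b'g(\lambda_n\rho)$ for all large $\rho$. Iterating this along arbitrarily long geometric progressions contradicts $c\le g\le C$.

So every pair of sequences is within $\{1\}$. Hence $\lambda^{-\beta}M(\lambda)$ is Cauchy in probability as $\lambda\to\infty$. Call its limit $Z^{\rm r}$. By Lemma 3, the limit is positive and the convergence holds in every $L^p$. By (2), $Z^{\rm r}$ is also the limit of $\lambda^{-\beta}F(\lambda)$, so it is a function of the trees.

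**Almost sure convergence.** Fix $\epsilon>0$. There is an $r$ such that, for all $\mu\ge r$ and $\rho\ge2$,
$$\mathbb P\left(\left|\frac{\mu^{-\beta}M(\mu\rho)}{r^{-\beta}M(r\rho)}-1\right|>\epsilon\right)\le C_\epsilon\rho^{-c}.$$
Indeed, a sequence of counterexamples with $r\to\infty$ would contradict Lemma 10. Letting $\mu\to\infty$ and adjusting $\epsilon$, we get
$$\mathbb P\big(|\lambda^{-\beta}M(\lambda)-Z^{\rm r}|>\epsilon Z^{\rm r}\big)\le C_\epsilon\lambda^{-c}.\tag{18}$$
Apply Borel–Cantelli along $\lambda=(1+\epsilon)^j$. Since $M$ is monotone, this gives almost sure convergence.

**The unrooted case.** There are countably many tripods. Each piece $P$ of a tripod has an almost sure limit $Z_P=\lim\lambda^{-\beta}M_P(\lambda)$. Define
$$Z^{\rm u}=\sup_{\text{tripods}}\,(Z_{P_1}+Z_{P_2}+Z_{P_3}),$$
which is a function of the trees. Gluing gives $\liminf\lambda^{-\beta}M^{\rm u}(\lambda)\ge Z^{\rm u}$.

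For the upper bound, take $\rho=\lambda^\sigma$ with $\sigma>0$ small, and $k=f(\lambda/\rho)$. An optimal unrooted set is either $k$-thin or splits into the three pieces of a heavy tripod. By (6), $\Theta_k(\lambda)\le\epsilon\lambda^\beta$ with probability at least $1-C_\epsilon\rho^{-0.1}$.

The property $\lambda^{-\beta}M_P(\lambda)>(1+\epsilon)Z_P+\epsilon$ has probability at most $C_\epsilon\lambda^{-c}$, uniformly over areas at most one. This follows from (18) when $|P|\ge\lambda^{-1/2}$, and from Markov's inequality otherwise. By (7), the probability that some heavy tripod has such a piece is at most $C_\epsilon\rho^3\lambda^{-c/4}$.

So for small $\sigma$, the inequality $\lambda^{-\beta}M^{\rm u}(\lambda)\le(1+\epsilon)Z^{\rm u}+3\epsilon$ fails with polynomially small probability. Almost sure convergence follows as before. Lemma 3(a) gives $Z^{\rm u}<\infty$ and convergence in $L^p$.

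**Fixed $n$.** Let $t_n$ be the $n$-th smallest third coordinate in the Poisson process. The first $n$ points induce a uniform labeled tanglegram that is independent of $t_n$, and $t_n/n\to1$ almost surely. So $M_n^{\rm r}=M(t_n)$ and $M_n^{\rm u}=M^{\rm u}(t_n)$ have the stated almost sure limits. The bound $\mathbb E(M_n^{\rm u})^p\le2\,\mathbb EM^{\rm u}(2n)^p$ gives convergence in $L^p$.

Khezeli [13] proved $\mathbb EM_n^{\rm u}=\Omega(n^{\beta'})$ for every $\beta'$ below a constant lying in $(0.4464,0.4465)$. Hence $\beta>0.4464$.

**Unbounded support.** Condition on the event, of positive probability, that $N$ samples from the two trees have the same shape. As in (G3), inequality (3) gives $Z^{\rm r}\ge cN^{1-2\beta}$ with conditional probability tending to one. So $Z^{\rm r}$ is unbounded, and hence so is $Z^{\rm u}\ge Z^{\rm r}$. ∎

## 9. Proof of Theorem B

Choose $(\pi,\mathcal G)$ uniformly among all pairs in which $\mathcal G$ is an ordered labeled tanglegram and $\pi\in\mathfrak S_n$ fixes $\mathcal G$. Each orbit contributes $n!$ such *fixed pairs*. So the isomorphism class of $\mathcal G$ is a uniform unlabeled tanglegram.

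Call a fixed pair *simple of order $j$* if $\pi$ is a product of $j$ disjoint transpositions, each swapping two leaves that form a cherry in both trees. Given $\pi$, contracting these cherries gives a uniform labeled tanglegram on $n-j$ leaves. The contraction changes the maximum agreement size by at most $j$.

By Theorem A, it therefore suffices in the ordered case to show that the random fixed pair is simple with probability tending to one, and that its order is tight. For rooted trees this phenomenon also underlies [6, 14].

**Rooted trees.** For fixed $j$, the number of simple pairs of order $j$ is
$$\frac{n!}{2^jj!\,(n-2j)!}\big((2n-2j-3)!!\big)^2\sim\frac{((2n-3)!!)^2}{8^jj!}.$$
The total number of fixed pairs is asymptotic to $e^{1/8}((2n-3)!!)^2$, by [6, Corollary 8] (see also [16]). Since $\sum_j8^{-j}/j!=e^{1/8}$, the claim follows.

**Unrooted trees.** Put $B_n=((2n-5)!!)^2$. The number of simple pairs of order $j$ is now asymptotic to $B_n/(8^jj!)$. Rooting at a leaf fixed by $\pi$ and using the rooted count gives
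$$\sum_{(\pi,\mathcal G)}\#\{\text{fixed points of }\pi\}\sim n\,e^{1/8}B_n.$$
The simple pairs of bounded order account for all but an arbitrarily small fraction of this sum. So the other pairs with at least $n/2$ fixed points are negligible.

If $\pi$ has fewer than $n/2$ fixed points, its cycle type $\mu$ has at most $3n/4$ parts. The order of its centralizer is then $z_\mu\le2^nn^{3n/4}$. Let $u_\mu$ be the number of trees fixed by $\pi$. By Burnside's lemma, $\sum_\mu u_\mu/z_\mu$ is the number of unlabeled trees, which is at most $4^n$. Summing over these cycle types, the number of such pairs is
$$n!\sum_\mu u_\mu^2/z_\mu\le n!\,32^nn^{3n/4}=o(B_n).$$

**Unordered tanglegrams.** Gessel [11, §§4–5] shows that their number is
$$\frac12\sum_{\mu\vdash n}\frac{r_\mu^2+r_{\mu^2}}{z_\mu}.$$
Here $r_\mu$ counts the trees (rooted or unrooted, as appropriate) fixed by a permutation of type $\mu$, and $\mu^2$ is the type of its square.

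So the number of ordered unlabeled tanglegrams fixed by exchanging the two trees is $\sum_\mu r_{\mu^2}/z_\mu\le r_{1^n}$. The total number of ordered unlabeled tanglegrams is at least $r_{1^n}^2/n!$, and $n!/r_{1^n}\to0$. Forgetting the order therefore maps the uniform law to a law within total variation distance $o(1)$ of the uniform law on unordered tanglegrams. ∎

## References

1. A. Adhikari, J. Borga, T. Budzinski, W. Da Silva, D. Sénizergues, *The longest increasing subsequence of Brownian separable permutons*, arXiv:2506.19123.
2. D. Aldous, *Recursive self-similarity for random trees, random triangulations and Brownian excursion*, Ann. Probab. 22 (1994).
3. D. Aldous, *On the largest common subtree of random leaf-labeled binary trees*, SIAM J. Discrete Math. 36 (2022), 299–314.
4. J. Bäumler, C. Kerriou, B. Lodewijks, J. Martin, E. Powierski, M. Z. Rácz, A. Sridhar, *On the largest common subtree of uniform attachment trees*, arXiv:2609.30098.
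5. D. I. Bernstein, L. S. T. Ho, C. Long, M. Steel, K. St. John, S. Sullivant, *Bounds on the expected size of the maximum agreement subtree*, SIAM J. Discrete Math. 29 (2015), 2065–2074.
6. S. Billey, M. Konvalinka, F. A. Matsen IV, *On the enumeration of tanglegrams and tangled chains*, arXiv:1507.04976.
7. D. Bryant, A. McKenzie, M. Steel, *The size of a maximum agreement subtree for random binary trees*, in BioConsensus, DIMACS Series, AMS, 2003.
8. T. Budzinski, D. Sénizergues, *Maximum agreement subtrees and Hölder homeomorphisms between Brownian trees*, J. Éc. polytech. Math. 11 (2024), 395–430.
9. J. Ding, E. Gwynne, *Uniqueness of the critical and supercritical Liouville quantum gravity metrics*, Proc. London Math. Soc. 126 (2023).
10. P. Flajolet, A. Odlyzko, *The average height of binary trees and other simple trees*, J. Comput. System Sci. 25 (1982).
11. I. M. Gessel, *Counting tanglegrams with species*, arXiv:1509.03867.
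12. E. Gwynne, J. Miller, *Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$*, Invent. Math. 223 (2021).
13. A. Khezeli, *An improved lower bound on the largest common subtree of random leaf-labeled binary trees*, arXiv:2208.05148.
14. M. Konvalinka, S. Wagner, *The shape of random tanglegrams*, arXiv:1512.01168.
15. G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.
16. F. A. Matsen IV, S. Billey, A. Kas, M. Konvalinka, *Tanglegrams: a reduction tool for mathematical phylogenetics*, arXiv:1507.04784.
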